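\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\renewcommand\H{{\mathbf{H}}}
\newcommand\T{{\mathbf{T}}}
\newcommand\E{{\mathrm{E}}}
\newcommand\en{{\mathbf{e}}}
\newcommand\fl{{\mathbf{f}}}
\newcommand\II{{\mathrm{II}}}
\newcommand\eps{{\varepsilon}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Uniform bounds and blowup for wave maps]{Uniform spacetime bounds for wave maps, and blowup for negatively curved targets}
\author{Claude}
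\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two-dimensional wave maps into any compact target obey a spacetime bound depending only on the energy, whenever the energy is below that of every non-constant harmonic sphere. For compact targets of nonpositive curvature and their covers, including hyperbolic space, the bound holds at all energies and is explicit.

We also show that negative curvature does not by itself imply global regularity. In two dimensions there is a Cartan--Hadamard target with blowup at arbitrarily small energy. In every dimension $d\geq 3$ there is blowup for closed targets whose curvature is arbitrarily close to $-1$.
\end{abstract}

\maketitle

\section{Introduction}

This paper addresses two questions raised by the global regularity theorem for wave maps into hyperbolic space: how large a solution can be in terms of its energy, and which targets can replace hyperbolic space. We first fix some terminology.

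We give $\R^{1+d}$ the metric $g=-dt^2+|dx|^2$, which we use to raise Greek indices and to take traces. Let $(N,h)$ be a complete connected Riemannian manifold. A \emph{wave map} is a smooth $N$-valued solution of
\begin{equation}\label{wm}
(\phi^*\nabla)^\alpha\partial_\alpha\phi=0.
\end{equation}
A wave map on a slab $I\times\R^d$ is \emph{classical} if it equals a constant plus a function that is Schwartz in space, and \emph{global} if $I=\R$. Classical initial data are defined likewise. The stress-energy tensor
$$\T_{\alpha\beta}:=\langle\partial_\alpha\phi,\partial_\beta\phi\rangle_h-\tfrac12 g_{\alpha\beta}\langle\partial^\gamma\phi,\partial_\gamma\phi\rangle_h$$
of a wave map is divergence-free, so the energy $\E(\phi):=\int_{\R^d}\T_{00}\,dx$ is conserved. Equation \eqref{wm} is invariant under translations, time reversal, dilations and Lorentz transformations. When $d=2$, the first three preserve the energy.

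In the series \cite{tao-series}, concluded in \cite{tao7}, Tao showed that for $d=2$ and $N=\H^m$ all classical data have global solutions, with a spacetime bound depending only on the energy. Krieger and Schlag \cite{ks} obtained such a result for $\H^2$. Both proofs argue by contradiction and compactness, and give no formula for the bound.

Sterbenz and Tataru \cite{st1}, \cite{st2} treated all compact targets. Let $E_*(N)$ be the infimal energy of a non-constant finite energy harmonic map $\R^2\to N$. If there is no such map, as happens in nonpositive curvature, set $E_*(N):=\infty$. They proved that solutions of energy less than $E_*(N)$ are global and have finite norm in a critical space $S$, recalled in Section \ref{notation-sec}; see \cite{lo} for a refinement. In \cite[\S1.2]{st2} they ask for a constructive bound $\|\phi\|_S\leq F(\E(\phi))$, noting that this does not seem to follow from their results. A uniform bound for radial maps into spheres was proved in \cite{ckl}.

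Our main result combines the uniformity of \cite{tao7} with the generality of \cite{st2}. To our knowledge, its second part is the first explicit bound for arbitrary large data, even for hyperbolic targets.

\begin{theorem}[Uniform spacetime bound]\label{main}
Let $d=2$, let $N$ be compact, and let $0<E<E_*(N)$.
\begin{itemize}
\item[(i)] There is $F(E)<\infty$ such that $\|\phi\|_{S(I)}\leq F(E)$ for every classical wave map $\phi$ with $\E(\phi)\leq E$ and every compact interval $I$.
\item[(ii)] If $N$ has nonpositive sectional curvature, then for every $E>0$ one may take
$$F(E)=\exp\exp\exp\exp\exp\big(C(1+E)^C\big),$$
where $C$ is independent of $E$.
\end{itemize}
\end{theorem}

No such bound holds for $E>E_*(N)$, as one sees by truncating a harmonic map far from the origin. The theorem has a consequence that involves no gauge or embedding. It applies to $\H^m$ and, by \cite{borel}, to every symmetric space of noncompact type.

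\begin{corollary}[Intrinsic bound]\label{intrinsic}
Let $N,E,F(E)$ be as in Theorem \ref{main}, and let $\tilde N$ be a Riemannian cover of $N$. Then classical data in $\tilde N$ of energy at most $E$ have a global solution, and
$$\big\|\langle\partial^\alpha\phi,\partial_\alpha\phi\rangle_h\big\|_{L^2_t\dot H^{-1/2}_x(\R^{1+2})}\lesssim F(E)^2.$$
\end{corollary}

Regularity for $\H^m$ is usually attributed to the sign of the curvature. One would therefore like to dispense with the compact quotient, and prove global regularity for every complete negatively curved target. This is false, even for small energy.

\begin{theorem}[Blowup in two dimensions]\label{blow2}
There is a complete metric on $\R^4$ with sectional curvature at most $-1$ that has the following property. For every $\eta>0$ there are smooth data on $\R^2$, constant outside a compact set and of energy less than $\eta$, that have no global smooth solution.
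\end{theorem}

The restriction to two dimensions cannot be removed either.

\begin{theorem}[Blowup in higher dimensions]\label{blow3}
For every $\eta>0$ there is a closed five-dimensional manifold with sectional curvatures in $[-1-\eta,-1]$ that has the following property. For every $d\geq3$ there are smooth data on $\R^d$, constant outside a compact set, that have no global smooth solution.
\end{theorem}

Blowup for negatively curved targets was previously obtained for $d=7$ in \cite{cst}, for $d\geq8$ in \cite{dg}, and recently for $d=6$ in \cite{wei}. All of these examples are self-similar, with noncompact targets. The dimensions $3\leq d\leq5$ had remained open.

\begin{remark}
The construction for Theorem \ref{blow2} gives no lower bound on the curvature. We do not settle global regularity for $d=2$ and Cartan--Hadamard targets of bounded geometry without compact quotient, nor for $d\geq3$ and constant curvature. We do not claim that the bound in Theorem \ref{main}(ii) is optimal, and we do not compare the $S$ norm with the caloric gauge norms of \cite{tao7}.
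\end{remark}

Theorem \ref{main} is proved in Sections \ref{conc-sec}--\ref{bound-sec}. We use the energy dispersion theorem of \cite{st1} as a black box, so that only moments of concentration need attention. There are three ingredients.
\begin{enumerate}
\item Near a moment of concentration, the solution can be assembled from solutions of smaller energy (Section \ref{conc-sec}).
\item Almost self-similar solutions do not exist (Section \ref{rigid-sec}).
\item Consequently, each concentration requires a definite amount of energy in a suitable annulus about any sufficiently earlier or later point (Section \ref{local-sec}). This limits the number of concentrations.
\end{enumerate}
The induction on energy and the final pigeonholing follow ideas of Bourgain \cite{bourgain}. The second and third ingredients are a uniform version of the bubbling analysis in \cite{st2}, whose monotonicity formula goes back to \cite{grillakis} and \cite{tao-series}.

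Theorems \ref{blow2} and \ref{blow3} are proved in Sections \ref{stress-sec}--\ref{blow3-sec}. We choose the stress-energy tensor first and the target afterwards, a strategy introduced by Tao \cite{tao-super} for defocusing wave systems. Here the tensor is that of freely streaming particles, and the wave map parametrises a convex hypersurface.

\section{Notation}\label{notation-sec}

\subsection{Asymptotic notation}
Until the end of Section \ref{bound-sec} we take $d=2$, and $N$ is a compact manifold isometrically embedded in a Euclidean space, with second fundamental form $\II$. Thus \eqref{wm} reads $\Box\phi=\II(\phi)(\partial^\alpha\phi,\partial_\alpha\phi)$. We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$, where $C$ depends only on the embedded manifold $N$. In particular, $C$ never depends on the energy.

\subsection{Function spaces}
Let $P_k$ be the spatial Littlewood--Paley projections, and let $S(I)$ be the space denoted $S[I]$ in \cite{st1}. Its norm controls $L^\infty_{t,x}$, is monotone in $I$, and is invariant up to constants under translations and dilations. We need only the following facts.

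\begin{theorem}[Known estimates]\label{known}
There is $C_0$ such that the following hold.
\begin{itemize}
\item[(i)] (Subdivision) If $I$ is a union of consecutive intervals $I_j$, then $\|f\|_{S(I)}\lesssim\sum_j\|f\|_{S(I_j)}$.
\item[(ii)] (Algebra and energy estimate) We have $\|ff'\|_{S(I)}\lesssim\|f\|_{S(I)}\|f'\|_{S(I)}$. For $t_0\in I$,
$$\|f\|_{S(I)}\lesssim\|f\|_{L^\infty_{t,x}}+\|\nabla_{t,x}f(t_0)\|_{L^2_x}+\|\Box f\|_{L^1_tL^2_x}.$$
\item[(iii)] (Null form) We have $\|\partial^\alpha f\,\partial_\alpha f'\|_{L^2_t\dot H^{-1/2}_x(I\times\R^2)}\lesssim\|f\|_{S(I)}\|f'\|_{S(I)}$.
\item[(iv)] (Small energy) Classical data of sufficiently small energy have a global solution with $\|\phi\|_{S(\R)}\lesssim1$.
\item[(v)] (Energy dispersion) Let $\E(\phi)\leq E$ and
\begin{equation}\label{eps-def}
\eps:=\exp\big(-\exp(C_0(1+E)^{C_0})\big).
\end{equation}
If $\sup_k\|P_k\phi\|_{L^\infty(I\times\R^2)}\leq\eps$, then $\|\phi\|_{S(I)}\leq1/\eps$.
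\item[(vi)] (Regularity) Classical data of energy less than $E_*(N)$ have a global classical solution.
\end{itemize}
\end{theorem}

Items (i)--(iii) follow from \cite[Proposition 2.3]{st1}. For (iii), one sums the bound stated there,
$$\|P_k(\partial^\alpha f_{k_1}\partial_\alpha f'_{k_2})\|_{L^2_{t,x}}\lesssim2^{\frac12\min k_i}\,2^{-(\frac12+c)(\max k_i-k)}\|f_{k_1}\|_S\|f'_{k_2}\|_S,$$
in which $c>0$, $f_{k_1}=P_{k_1}f$ and $f'_{k_2}=P_{k_2}f'$. Item (iv) is due to \cite{tao2}, \cite{tataru}. Item (v) is \cite[Theorem 1.3, Remark 1.6]{st1}, and (vi) is \cite[Corollary 1.4]{st2}.

We now fix $E<E_*(N)$ and define $\eps$ by \eqref{eps-def}. By enlarging $C_0$ we may assume that $E\leq1/\eps$, and that $\eps$ is small enough to absorb implied constants. In Sections \ref{conc-sec}--\ref{bound-sec}, $\phi$ denotes a global classical wave map with $\E(\phi)\leq E$.

\subsection{Hyperbolic coordinates}
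In the cone $t>|x|$ we write $(t,x)=e^\tau(\cosh\xi,\omega\sinh\xi)$ and regard $z=(\xi,\omega)$ as a point of $\H^2$. Let $D_R:=\{\xi\leq R\}\subset\H^2$, and let $B(z,r)$ denote a geodesic disc. For any $w$,
\begin{equation}\label{form}
\partial^\alpha\phi\cdot\partial_\alpha w\ dt\,dx=e^\tau(\nabla_z\phi\cdot\nabla_zw-\phi_\tau\cdot w_\tau)\ d\tau\,dz.
\end{equation}
The density $\en:=\frac12(|\phi_\tau|^2+|\nabla_z\phi|^2)$ obeys $\partial_\tau\en=\operatorname{div}_z(\phi_\tau\cdot\nabla_z\phi)-|\phi_\tau|^2$. Hence
\begin{equation}\label{local-en}
\int_{B(z,r)}\en(\tau)\lesssim\int_{B(z,r+|\tau-\tau'|)}\en(\tau')\qquad\text{for }|\tau-\tau'|\leq1.
\end{equation}
The flux of the ordinary energy through a hyperboloid has density $\fl:=\en\cosh\xi-\phi_\tau\cdot\phi_\xi\sinh\xi$. Thus, for every $\tau$ and every $0<\alpha<1$,
\begin{equation}\label{flux}
\int_{\H^2}\fl\,dz\leq E,\qquad \fl\geq e^{-\xi}\en,\qquad
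\fl\geq\frac{\cosh\xi}2\Big((1-\alpha)|\nabla_z\phi|^2-\frac{|\phi_\tau|^2}\alpha\Big).
\end{equation}

\begin{lemma}[Truncation of data]\label{trunc}
Suppose that classical data $(\phi_0,\phi_1)$ have energy at most $\eta$ in the annulus $\{\varrho\leq|x-y|\leq2\varrho\}$, where $\eta>0$ is small. Then:
\begin{itemize}
\item[(i)] there are classical data agreeing with them on $B(y,\varrho)$, of energy at most $O(\eta)$ plus the original energy in $B(y,2\varrho)$;
\item[(ii)] there are classical data agreeing with them outside $B(y,2\varrho)$, of energy at most $O(\eta)$ plus the original energy outside $B(y,\varrho)$.
\end{itemize}
In (i) the original data need only be defined and smooth on $B(y,2\varrho)$.
\end{lemma}

\begin{proof}
Normalise $y=0$ and $\varrho=1$. Choose $\varrho'\in[\frac43,\frac53]$ with $\int_{S^1}|\partial_\omega\phi_0(\varrho'\omega)|^2\,d\omega\lesssim\eta$. This loop stays within $O(\eta^{1/2})$ of some $a\in N$. Let $\Pi$ be the nearest point projection to $N$, and let $\chi$ be a bump function on $[\frac12,2]$ with $\chi(1)=1$. The map
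$$x\mapsto\Pi\big(a+\chi(|x|/\varrho')(\phi_0(\varrho'x/|x|)-a)\big)$$
has energy $O(\eta)$ and equals $\phi_0$ on $|x|=\varrho'$. Substitute it for $\phi_0$ on the unwanted side of this circle. Then mollify and project near the circle, which costs arbitrarily little energy. Finally, multiply $\phi_1$ by a cutoff supported where $\phi_0$ is unchanged.
\end{proof}

\section{Concentration implies a short-time bound}\label{conc-sec}

We first record what a failure of energy dispersion means in physical space.

\begin{definition}[Concentration disc]
A triple $(t_0,x_0,r)$ is a \emph{concentration disc} if
\begin{equation}\label{disc}
\int_{B(x_0,r)\setminus Z}|\omega\cdot\nabla_x\phi(t_0,x)|^2\,dx\geq\eps^9
\end{equation}
for every unit vector $\omega$ and every measurable $Z\subset\R^2$ with $|Z|\leq\eps^{20}r^2$.
\end{definition}

\begin{lemma}[Failure of dispersion]\label{event}
If $|P_k\phi(t_0,x_0)|>\eps$, then $(t_0,x_0,\eps^{-4}2^{-k})$ is a concentration disc.
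\end{lemma}

\begin{proof}
Rescale to $k=0$ and suppress $t_0$. The trace inequality gives
$$\int_\R|P_0\phi(x_0+s\omega)|^2\,ds\lesssim\eps^{-1}.$$
So $|P_0\phi(x_0+s\omega)|\leq\eps/2$ for some $0<s\lesssim\eps^{-3}$. Hence $|P_0(\omega\cdot\nabla\phi)(x_1)|\gtrsim\eps^4$ at some point $x_1=x_0+O(\eps^{-3})$.

Write this quantity as a convolution of $\omega\cdot\nabla\phi$ with a Schwartz function, and apply Cauchy--Schwarz. A set $Z$ of measure at most $\eps^{12}$ contributes $O(\eps^{11/2})$. The complement of $B(x_0,\eps^{-4})$ contributes $O(\eps^{10})$. On the remaining region, therefore, $\omega\cdot\nabla\phi$ has $L^2$ norm $\gtrsim\eps^4$.
\end{proof}

For $E'\leq E$, let $F(E')\in[1,\infty]$ be the least number that bounds $\|\phi\|_{S(I)}$ for all compact $I$ and all $\phi$ with $\E(\phi)\leq E'$. In particular $F(E')=1$ for $E'<0$. Set
$$m:=\lceil\eps^{-12}\rceil,\qquad\sigma:=2^{-m-2}\eps^{11}.$$

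\begin{proposition}[Synthesis from smaller energy]\label{short}
If $(t_0,x_0,r)$ is a concentration disc, then
$$\|\phi\|_{S([t_0-\sigma r,t_0+\sigma r])}\leq\sigma^{-5}F(\E(\phi)-\eps^{10}).$$
\end{proposition}

\begin{proof}
Normalise $(t_0,x_0,r)=(0,0,1)$, and put $I:=[-\sigma,\sigma]$.

Let $y\in\R^2$. Among the annuli $\{\varrho\leq|x-y|\leq2\varrho\}$ with $\varrho=2^{-j}\eps^{11}$, $1\leq j\leq m$, one has energy at most $\eps^{11}$ at time $0$. By \eqref{disc} with $Z=B(y,\eps^{11})$, the energy in $Z$ is at most $\E(\phi)-\frac12\eps^9$. Lemma \ref{trunc}(i) and Theorem \ref{known}(vi) thus give a global wave map $\phi^y$ of energy at most $\E(\phi)-\eps^{10}$. Since $\varrho\geq4\sigma$, finite speed of propagation shows that $\phi^y=\phi$ on $I\times B(y,3\sigma)$.

Now argue in the same way with the annuli centred at $0$ with $\varrho=2^j$, $0\leq j<m$, using Lemma \ref{trunc}(ii). This discards the energy in $B(0,1)$. We obtain a wave map $\phi^\infty$ of energy at most $\E(\phi)-\eps^{10}$ that equals $\phi$ on $I\times\{|x|\geq2^{m+1}\}$.

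Choose $O(\sigma^{-4})$ bump functions $\chi_i$, adapted to discs $B(y_i,3\sigma)$, whose sum is $1$ on $B(0,2^{m+1})$. On $I\times\R^2$ we then have
$$\phi=\phi^\infty+\sum_i\chi_i(\phi^{y_i}-\phi^\infty).$$
The energy estimate in Theorem \ref{known}(ii) gives $\|\chi_i\|_{S(I)}\lesssim1$, and the algebra property finishes the proof.
\end{proof}

\section{Exclusion of almost self-similar solutions}\label{rigid-sec}

Throughout this section $0<\theta\leq\eps$ and $L\geq\theta^{-100}$.

\begin{definition}[Almost self-similarity]
We call $\phi$ \emph{$(\theta,L)$-self-similar} if
\begin{align}
\frac1{2r}\int_{-r}^r\int_{D_L}|\phi_\tau|^2\,dz\,d\tau&\leq e^{-4L}\quad\text{for all }0<r\leq1,\label{ss-a}\\
\int_{D_{\log(1/\theta)}}\en(0,z)\,dz&\geq\theta.\label{ss-b}
\end{align}
\end{definition}

\begin{proposition}[Rigidity]\label{rigid}
For each $\theta$ there is $L$ such that no wave map of energy at most $E$ is $(\theta,L)$-self-similar. If $N$ has nonpositive curvature, one can take $L=\theta^{-100}$.
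\end{proposition}

The proof occupies the rest of the section. Note first that \eqref{ss-a} and \eqref{flux} with $\alpha=e^{-L}$ give
\begin{equation}\label{weighted}
\frac1{2r}\int_{-r}^r\int_{D_L}\frac{\cosh\xi}2|\nabla_z\phi|^2\,dz\,d\tau\leq\frac{E+e^{-2L}}{1-e^{-L}}\quad\text{for }0<r\leq1.
\end{equation}

\subsection{Locating an oscillation}
Write $Q(z_0,r):=[-r,r]\times B(z_0,2r)$.

\begin{lemma}[Small energy estimate]\label{cacc}
There is $\eta_0>0$, depending only on $N$, with the following property. Suppose that $r\leq\eta_0$ and $\int_{B(z_0,20r)}\en(0)\leq\eta_0$. Then every $w\in H^1\cap L^\infty$ supported in $Q(z_0,r)$ obeys
\begin{multline*}
\frac1r\Big|\iint e^\tau(\nabla_z\phi\cdot\nabla_zw-\phi_\tau\cdot w_\tau)\,d\tau\,dz\Big|\\
\lesssim\big(\|w\|_{L^\infty}+r^{-1/2}\|\nabla_{\tau,z}w\|_{L^2}\big)^{1/2}\big(r^{-3/2}\|w\|_{L^2}\big)^{1/2}.
\end{multline*}
\end{lemma}

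\begin{proof}
The claim is local and Lorentz invariant, so we may place $z_0$ at $\xi=0$. The forward light cone from the disc $\{t=1,|x|\leq16r\}$ meets the hyperboloid $\tau=0$ inside $B(z_0,20r)$. By the energy identity, this disc carries energy $O(\eta_0)$.

Lemma \ref{trunc}(i) and Theorem \ref{known}(iv) give a wave map $\phi'$ with $\|\phi'\|_{S(\R)}\lesssim1$ that equals $\phi$ on $\{|t-1|+|x|\leq8r\}$. This set contains $Q(z_0,r)$. By \eqref{form} and the equation, the integral to be bounded is, up to sign,
$$\iint W(\partial^\alpha\phi',\partial_\alpha\phi')\,dt\,dx,\qquad W:=w\cdot\II(\phi).$$
By Theorem \ref{known}(iii) this is $O(\|W\|_{L^2}^{1/2}\|\nabla_xW\|_{L^2}^{1/2})$. Finally, $\|W\|_{L^2}\lesssim\|w\|_{L^2}$, and \eqref{local-en} gives $\|\nabla_xW\|_{L^2}\lesssim\|\nabla_{\tau,z}w\|_{L^2}+r^{1/2}\|w\|_{L^\infty}$.
\end{proof}

\begin{lemma}[Definite oscillation]\label{osc}
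If $\phi$ is $(\theta,L)$-self-similar, then there are $z_1\in D_{\log(1/\theta)+1}$ and $0<r\leq\theta$ such that $Q:=Q(z_1,r)$ obeys
\begin{equation}\label{osc-eq}
\int_Q\en\lesssim\theta^5r\qquad\text{and}\qquad\|\phi-a\|_{L^2(Q)}\gtrsim\theta^{10}r^{3/2}
\end{equation}
for every $a$ in the convex hull of $N$.
\end{lemma}

\begin{proof}
Call a disc \emph{heavy} if the integral of $\en(0)$ over it is at least $\theta^5$. The set $D_{\log(1/\theta)}$ is covered by $O(\theta^{-3})$ discs of radius $\theta$ centred in it. By \eqref{ss-b}, one of them is heavy.

Given a heavy disc $B(z,r)$, replace it by a heavy disc $B(z',r/2)$ with $z'\in B(z,20r)$ whenever one exists. Since $\phi$ is smooth, this process stops at some $B(z_1,r)$, and the centre has moved by at most $40\theta$. As no further replacement is possible, $\int_{B(z_1,20r)}\en(0)\lesssim\theta^5$. So Lemma \ref{cacc} applies. Moreover, \eqref{local-en} gives the first claim, together with
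$$\int_{Q'}\en\gtrsim\theta^5r,\qquad Q':=[-r/2,r/2]\times B(z_1,3r/2).$$

Let $\eta:=r^{-3/2}\|\phi-a\|_{L^2(Q)}\lesssim1$. Apply Lemma \ref{cacc} with $w=\chi(\phi-a)$, where $\chi\geq0$ is a bump function adapted to $Q$ and equal to $1$ on $Q'$. The terms containing a derivative of $\chi$ contribute $O(\eta)$, and \eqref{ss-a} controls $|\phi_\tau|^2$. We obtain $\theta^5\lesssim\eta^{1/2}+\eta+e^{-4L}$, so $\eta\gtrsim\theta^{10}$.
\end{proof}

\subsection{Nonpositive curvature}
Suppose that $N$ has nonpositive curvature and that $\phi$ is $(\theta,L)$-self-similar with $L=\theta^{-100}$. Take $z_1,r,Q$ from Lemma \ref{osc}, and lift $\phi$ to a map $\tilde\phi$ into the universal cover.

Integrating along segments and using \eqref{osc-eq}, we see that $\dist(\tilde\phi(q),\tilde\phi(q'))$ has mean $O(1)$ over $(q,q')\in Q\times Q$. So for some point $p$ the function $f:=(1+\dist(\cdot,p)^2)^{1/2}$ is such that $f(\tilde\phi)$ has mean $O(1)$ on $Q$. Since $|\nabla f|\leq1$, the Sobolev inequality gives
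\begin{equation}\label{cube}
r^{-3}\int_Qf(\tilde\phi)^3\lesssim1.
\end{equation}

The curvature is nonpositive and bounded, so Hessian comparison gives $f^{-3}h\leq\nabla^2f\lesssim h$. We also have $\Box f(\tilde\phi)=\nabla^2f(\partial^\alpha\tilde\phi,\partial_\alpha\tilde\phi)$. We test this identity against $\chi(\tau)\zeta(z)$. Here $\chi$ is a bump function on $[-2r,2r]$ equal to $1$ on $[-r,r]$, and $0\leq\zeta\leq1$ is Lipschitz, supported in $D_L$, and equal to $1$ on $B(z_1,2r)$. By \eqref{form}, \eqref{ss-a}, \eqref{weighted} and Cauchy--Schwarz,
\begin{equation}\label{convex}
\frac1r\int_Q\frac{|\nabla_{\tau,z}\phi|^2}{f(\tilde\phi)^3}\lesssim e^{-4L}+\frac{|\supp\zeta|^{1/2}}re^{-2L}+\Big(\frac1\theta\int_{\H^2}\frac{|\nabla\zeta|^2}{\cosh\xi}\Big)^{1/2}.
\end{equation}

If $r\leq e^{-L}$, let $\zeta$ decrease from $1$ to $0$ linearly in $\log\dist(z,z_1)$, between the radii $2r$ and $e^Lr$. If $r>e^{-L}$, let $\zeta$ decrease from $1$ to $0$ linearly in $\xi$, between $L/2$ and $L$. In both cases
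$$|\supp\zeta|^{1/2}\lesssim e^{3L/2}r,\qquad\int_{\H^2}\frac{|\nabla\zeta|^2}{\cosh\xi}\lesssim\frac1L.$$
So \eqref{convex} is $O((\theta L)^{-1/2})$. By \eqref{cube} and Cauchy--Schwarz, $r^{-2}\int_Q|\nabla_{\tau,z}\phi|\lesssim(\theta L)^{-1/4}$.

Let $a$ be the mean of $\phi$ on $Q$. The $L^1$ Poincar\'e inequality and the boundedness of $\phi$ now give
$$r^{-3}\|\phi-a\|_{L^2(Q)}^2\lesssim(\theta L)^{-1/4}=\theta^{99/4}.$$
This contradicts \eqref{osc-eq}.

\subsection{General targets}
Suppose that $\phi_n$ is $(\theta,L_n)$-self-similar with $L_n\to\infty$, and take $z_n,r_n$ from Lemma \ref{osc}. We pass to subsequences freely, and assume that $z_n$ and $r_n$ converge.

If $\lim r_n>0$, put $M:=\H^2$. If $r_n\to0$, put $M:=\R^2$, and rescale both $\tau$ and the normal coordinates about $z_n$ by the factor $r_n$; the rescaled metrics converge smoothly to the flat one. By \eqref{ss-a} and \eqref{weighted}, the resulting maps converge weakly in $H^1_{\mathrm{loc}}([-1,1]\times M)$ and strongly in $L^2_{\mathrm{loc}}$, and their $\tau$-derivatives tend to zero in $L^2_{\mathrm{loc}}$. The limit is thus a map $\Phi:M\to N$ of energy at most $E$. It is non-constant by \eqref{osc-eq}.

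We claim that $\Phi$ is harmonic. By \eqref{flux}, the (rescaled) measures $\en_n(0)\,dz$ converge weakly to a locally finite measure. Let $\Sigma$ be its discrete set of atoms of mass at least $\eta_0$. About each point of $M\setminus\Sigma$, Lemma \ref{cacc} applies on a cylinder that is independent of $n$ in the rescaled coordinates. Taking $w=\chi(\phi_n-\Phi)$, with $\chi$ a bump function on this cylinder, gives
$$\iint\chi\,\nabla_z\phi_n\cdot\nabla_z(\phi_n-\Phi)\to0,$$
up to a positive smooth weight. So the convergence is strong in $H^1$ there, and we may pass to the limit in the equation. Thus $\Phi$ is weakly harmonic off $\Sigma$. Points have zero capacity and $\Phi\in H^1_{\mathrm{loc}}\cap L^\infty$, so $\Phi$ is weakly harmonic on $M$. By H\'elein's theorem \cite{helein}, that weakly harmonic maps from surfaces to compact manifolds are smooth, the claim follows.

If $M=\R^2$, this contradicts $E<E_*(N)$. If $M=\H^2$, use the conformal disc model $\{|y|<1\}$, in which \eqref{weighted} gives
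$$\int_{|y|<1}\frac{|\nabla\Phi|^2}{1-|y|}\,dy<\infty.$$
Hence $\int_{|y|=\varrho_j}|\nabla\Phi|^2\to0$ for some radii $\varrho_j\to1$. The tangential part of this shows that $\Phi$ has constant trace. The normal part shows that the extension of $\Phi$ by this constant is weakly harmonic on $\R^2$. The extension is smooth by \cite{helein}, non-constant, and of energy at most $E$. This again contradicts $E<E_*(N)$, and Proposition \ref{rigid} follows.

\section{Concentration implies spatial delocalisation}\label{local-sec}

Set $\theta:=\eps^{30}$, take $L$ from Proposition \ref{rigid}, and put $\delta:=\exp(-e^{5L})$.

\begin{proposition}[Energy in an annulus]\label{annulus}
Let $(t_1,x_1,r)$ be a concentration disc, and let $(t_0,x_0)$ be a point with $|t_1-t_0|\geq\sigma r$. Put $R:=|(t_1,x_1)-(t_0,x_0)|$. Then
$$\int_{\delta R\leq|x-x_0|\leq R/\delta}\T_{00}(t_0,x)\,dx>\delta.$$
\end{proposition}

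\begin{proof}
Suppose not. By the symmetries we may take $R=1$, $(t_0,x_0)=(2\delta,0)$ and $t_1>t_0$. Then $t_1\leq2$ and $r\leq1/\sigma\leq1/(4\delta)$. Let
$$u:=t-|x|,\qquad v:=t+|x|,\qquad\mathcal C:=\{2\delta\leq t\leq t_1,\ u\geq\delta\}.$$
By the energy identity, the energy flux through the lateral boundary of $\mathcal C$ is at most $\delta$. So is the energy at time $t_1$ in $\{t_1-\delta\leq|x|\leq\delta^{-1}-1\}$.

\emph{Step 1: monotonicity.} Let $\partial_\pm:=\partial_t\pm\frac x{|x|}\cdot\nabla_x$, let $\partial_\perp$ be the unit angular derivative, and set
$$X:=e^{-\tau}\partial_\tau=\tfrac12(v/u)^{1/2}\partial_++\tfrac12(u/v)^{1/2}\partial_-.$$
One computes
$$\partial^\alpha(\T_{\alpha\beta}X^\beta)\,dt\,dx=|\phi_\tau|^2\,d\tau\,dz.$$
For a spacelike cross-section $\Sigma$ of $\mathcal C$, let $\mathcal M(\Sigma)$ be the flux of this current through $\Sigma$. On a hyperboloid it equals $\int_\Sigma\en\,dz$. On a time slice it is the integral of
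\begin{multline*}
\T(\partial_t,X)=\tfrac14(v/u)^{1/2}\big(|\partial_+\phi|^2+|\partial_\perp\phi|^2\big)\\
+\tfrac14(u/v)^{1/2}\big(|\partial_-\phi|^2+|\partial_\perp\phi|^2\big).
\end{multline*}
On the lateral boundary, $0\leq\T(\partial_+,X)\lesssim\delta^{-1/2}\T(\partial_+,\partial_t)$. Hence, if $\Sigma'$ lies to the future of $\Sigma$,
\begin{equation}\label{mono}
\mathcal M(\Sigma')+\iint|\phi_\tau|^2\,d\tau\,dz=\mathcal M(\Sigma)+O(\delta^{1/2}),
\end{equation}
where the integral is over the region between them. On the bottom slice $v/u\leq3$, so $\mathcal M\lesssim E$ there. It follows that
\begin{equation}\label{morawetz}
\iint_{\mathcal C}|\phi_\tau|^2\,d\tau\,dz\lesssim1/\eps.
\end{equation}

\emph{Step 2: a lower bound on the top slice.} Let $\Sigma_1$ be the top slice of $\mathcal C$, viewed as a disc in $\R^2$, and put $B:=B(x_1,r)\cap\Sigma_1$. The rest of $B(x_1,r)$ carries energy at most $\delta$. So \eqref{disc} gives
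\begin{equation}\label{disc2}
\int_{B\setminus Z}|\omega\cdot\nabla_x\phi(t_1,x)|^2\,dx\geq\tfrac12\eps^9\quad\text{whenever }|Z|\leq\eps^{20}r^2.
\end{equation}
In particular $|B|>\eps^{20}r^2$, which gives $r\leq2\eps^{-10}t_1$ and $|x_1|\leq t_1+r$. As $1\leq t_1+|x_1|$, we conclude that $t_1\geq\eps^{11}$.

We claim that $\mathcal M(\Sigma_1)\geq\eps^{27}$. The integrand dominates both $\frac12(u/v)^{1/2}|\nabla_x\phi|^2$ and $\frac12|\partial_\perp\phi|^2$. There are three cases.
\begin{itemize}
\item If $r\geq\eps^6t_1$, apply \eqref{disc2} with $Z=\{(1-\eps^{34})t_1\leq|x|\leq t_1\}$. On $B\setminus Z$ we have $u/v\gtrsim\eps^{34}$, so $\mathcal M(\Sigma_1)\gtrsim\eps^{26}$.
\item If $r<\eps^6t_1$ and $|x_1|\leq t_1/2$, then $u/v\gtrsim1$ on $B$, so $\mathcal M(\Sigma_1)\gtrsim\eps^9$.
\item If $r<\eps^6t_1$ and $|x_1|>t_1/2$, take $\omega$ orthogonal to $x_1$. On $B$ we have $|\omega\cdot\nabla_x\phi|\leq|\partial_\perp\phi|+O(\eps^6|\nabla_x\phi|)$. Since $\eps^{12}E\leq\eps^{11}$, we again get $\mathcal M(\Sigma_1)\gtrsim\eps^9$.
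\end{itemize}

\emph{Step 3: choice of a hyperboloid.} Let $J:=[\frac56\log\delta,\frac23\log\delta]$, an interval of length $e^{5L}/6$. For $\tau\in J$, the part of the hyperboloid on which $u\geq\delta$ is $\Sigma^\tau:=\{\tau\}\times D_{\tau-\log\delta}$. It contains $\{\tau\}\times D_L$ and lies in $2\delta\leq t\leq\delta^{1/3}$, so it is a cross-section of $\mathcal C$. By Step 2 and \eqref{mono},
$$\int_{\Sigma^\tau}\en\,dz\geq\eps^{28}\quad\text{for all }\tau\in J.$$

Apply the Hardy--Littlewood maximal inequality to $1_J(\tau)\int_{\Sigma^\tau}|\phi_\tau|^2\,dz$. By \eqref{morawetz}, the maximal function exceeds $e^{-4L}$ only on a set of measure $O(e^{4L}/\eps)$. Choose $\tau_0\in J$ outside this set, at distance at least $1$ from the endpoints of $J$. By continuity, we also have $\int_{\Sigma^{\tau_0}}|\phi_\tau|^2\leq e^{-4L}$.

From \eqref{flux} with $\alpha=\frac12$ we have $\en\leq2\fl/\cosh\xi+3|\phi_\tau|^2$. So the part of $\Sigma^{\tau_0}$ with $\xi\geq\log(1/\theta)$ contributes at most $4\theta E+3e^{-4L}\leq5\eps^{29}$ to $\int\en$. The remaining part therefore contributes at least $\theta$. After the dilation that moves $\tau_0$ to $0$, both \eqref{ss-a} and \eqref{ss-b} hold. This contradicts Proposition \ref{rigid}.
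\end{proof}

\section{The spacetime bound}\label{bound-sec}

We can now prove Theorem \ref{main}. Let $\E(\phi)\leq E'\leq E$, and let $I$ be a compact interval. Since $\phi$ is classical, there are only finitely many $k$ for which $|P_k\phi|$ exceeds $\eps$ somewhere on $I\times\R^2$.

We select intervals $I_1,I_2,\dots$ greedily. At stage $j$, consider all $(t,x,k)$ with $|P_k\phi(t,x)|>\eps$ and $t\in I\setminus\bigcup_{i<j}I_i$. If there are none, stop. Otherwise choose one, $(t_j,x_j,k_j)$, with least $k$, and set
$$p_j:=(t_j,x_j),\qquad r_j:=\eps^{-4}2^{-k_j},\qquad I_j:=[t_j-\sigma r_j,t_j+\sigma r_j].$$
By Lemma \ref{event}, each $(t_j,x_j,r_j)$ is a concentration disc. By construction, $|t_i-t_j|\geq\sigma\max(r_i,r_j)$ for $i\neq j$.

Fix $i$, and suppose that $n$ of the distances $|p_j-p_i|$ differ pairwise by factors of at least $4$. Proposition \ref{annulus} supplies $n$ annuli about $x_i$, each with energy more than $\delta$ at time $t_i$. No point lies in more than $O(\log\frac1\delta)$ of them. So $n\delta\lesssim E\log\frac1\delta$, and hence $n\leq\delta^{-2}$. By Lemma \ref{cover}, the selection stops after $\exp(O(\delta^{-2}))$ stages.

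On each $I_j$ we use Proposition \ref{short}. On each component of $I\setminus\bigcup_jI_j$ we use Theorem \ref{known}(v). Summing by Theorem \ref{known}(i) gives
$$F(E')\leq\exp(O(\delta^{-2}))\,F(E'-\eps^{10}).$$
After at most $\eps^{-11}+1$ iterations the argument of $F$ is negative. Therefore
$$F(E)\leq\exp(\delta^{-3})\leq\exp\exp\exp(6L),$$
which proves (i). In nonpositive curvature $L=\eps^{-3000}$, and (ii) follows from \eqref{eps-def}.

To deduce Corollary \ref{intrinsic}, project the data to $N$, solve there, and lift the solution. The density $\langle\partial^\alpha\phi,\partial_\alpha\phi\rangle_h$ is unchanged by the projection, so Theorem \ref{known}(iii) applies.

\section{Prescribing the stress-energy tensor}\label{stress-sec}

We turn to the blowup results. Our targets will contain a region with metric $h=ds^2+P_s$, where $P_s$ is a family of metrics on a manifold $Y$. Put $A:=\frac12\partial_sP$.

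Every tangent two-plane is spanned by $\cos\beta\,Y_1+\sin\beta\,\partial_s$ and $Y_2$, for some angle $\beta$ and some orthonormal $Y_1,Y_2$ tangent to $Y$. By the Gauss, Codazzi and Riccati equations, its curvature is
\begin{equation}\label{curv}
K_1\cos^2\beta+2K_2\sin\beta\cos\beta+K_3\sin^2\beta,
\end{equation}
where, with $K^P$ and $\nabla^P$ the curvature and connection of $P_s$,
\begin{align*}
K_1&=K^P(Y_1,Y_2)-A(Y_1,Y_1)A(Y_2,Y_2)+A(Y_1,Y_2)^2,\\
|K_2|&\leq2|\nabla^PA|_P,\\
K_3&=-\tfrac12\partial_s^2P(Y_2,Y_2)+|A(Y_2,\cdot)|_P^2.
\end{align*}

\begin{lemma}[Wave maps onto a hypersurface]\label{hyper}
Let $\Omega\subset\R^{1+d}$ be open, and let $\Psi:\Omega\to Y$ be a local diffeomorphism. Suppose that $G:=\Psi^*P_0$ obeys
\begin{equation}\label{cons}
\partial^\alpha\big(G_{\alpha\beta}-\tfrac12g_{\alpha\beta}\tr G\big)=0,
\end{equation}
and that $\tr\Psi^*(A|_{s=0})=0$. Then $\phi:=(0,\Psi)$ is a wave map.
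\end{lemma}

\begin{proof}
Let $w:=(\phi^*\nabla)^\alpha\partial_\alpha\phi$. The left side of \eqref{cons} equals $\langle w,\partial_\beta\phi\rangle_h$, so $w$ is normal to $\{s=0\}$. Its normal component is $-\tr\Psi^*(A|_{s=0})$, which vanishes.
\end{proof}

The trace here is Lorentzian, so a positive definite $A$ can be trace-free. This is why the construction is compatible with negative curvature. Equation \eqref{cons} is linear, and has many positive solutions.

\begin{lemma}[Free streaming]\label{stream}
Let $d\geq2$. Let $a\in L^1_{\mathrm{loc}}(\R^d)$, and let $b\geq0$ be a non-zero smooth function compactly supported in $\{|v|<1\}$. Define
\begin{align*}
G_v&:=(dt-v\cdot dx)^2+\frac{1-|v|^2}{d-1}\,g,\\
G(t,x)&:=\int a(x-tv)\,b(v)\,G_v\,dv.
\end{align*}
Then $G$ is smooth for $t<0$ and obeys \eqref{cons}. Moreover $G_v\geq0$, $\tr G_v=\frac2{d-1}(1-|v|^2)$, and $\int b(v)G_v\,dv$ is positive definite.
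\end{lemma}

\begin{proof}
The substitution $y=x-tv$ moves all dependence on $(t,x)$ into the smooth factor $b(v)G_v$ and the Jacobian $|t|^{-d}$. This gives smoothness. The trace formula is immediate, and it gives $G_v-\frac12g\tr G_v=(dt-v\cdot dx)^2$. So \eqref{cons} follows from $(\partial_t+v\cdot\nabla_x)\,a(x-tv)=0$ in the sense of distributions.

In the rest frame of $(1,v)$, the form $G_v$ is a positive multiple of $(d-2)\,dt^2+|dx|^2$. So $G_v$ is positive definite if $d\geq3$. If $d=2$, it is nonnegative with kernel spanned by $(1,v)$. These kernels are distinct for distinct $v$, and the last claim follows.
\end{proof}

\begin{lemma}[From a cone to initial data]\label{data}
Let $\phi$ be a wave map on $\{-\frac12\leq t<0,\ |x|\leq2|t|\}$ whose restriction to $\{|x|\leq|t|\}$ has no limit at the origin. Let $0\leq\chi\leq1$ be a bump function on $B(0,2)$ equal to $1$ on $B(0,1)$. For $0<T\leq\frac12$, define
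$$\phi_0(x):=\phi(-T,\chi(x/T)x),\qquad\phi_1(x):=\chi(x/T)\,(\partial_t\phi)(-T,\chi(x/T)x).$$
These data are smooth and constant outside a compact set, and they have no global smooth solution.
\end{lemma}

\begin{proof}
Place the data at time $-T$. By finite speed of propagation, a global smooth solution would equal $\phi$ on $\{-T\leq t<0,\ |x|\leq|t|\}$. It would also be continuous at the origin, a contradiction.
\end{proof}

\section{Blowup in two dimensions}\label{blow2-sec}

The geometric input for Theorem \ref{blow2} is the following.

\begin{proposition}[Convex realisation]\label{realise}
Let $G,B$ be smooth Riemannian metrics on $\R^3$ with $G>|dy|^2$. There is a complete metric $ds^2+P_s$ on $\R\times\R^3$, of sectional curvature at most $-\frac12$, such that $P_0=G$ and $A|_{s=0}$ is a positive function times $B$.
\end{proposition}

\begin{proof}
Put $H:=G-|dy|^2$. After multiplying $B$ by a positive function, we may assume that $B\geq2H+|dy|^2$. Choose a smooth function $\mu\geq2$ with $\mu H\geq2B$.

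Let $\ell$ be a smooth function on $\R^3$ with $0<\ell\leq\frac12$ and $|\nabla\ell|,|\nabla^2\ell|\leq1$. Such a function can be found below any prescribed positive continuous function: take a combination, with small positive coefficients, of a locally finite compactly supported partition of unity. Define
\begin{gather*}
\lambda:=\ell^{-5},\qquad B':=B-\lambda^{-1}|dy|^2,\qquad H_1:=\frac{\mu H-B'}{\mu-1},\qquad H_2:=\frac{B'-H}{\mu-1},\\
P_s:=e^{2s}|dy|^2+e^{2\lambda s}H_1+e^{2\mu\lambda s}H_2.
\end{gather*}
Both $H_i$ are positive definite, with $H_1+H_2=H$ and $H_1+\mu H_2=B'$. Thus $P_0=G$ and $A|_{s=0}=\lambda B$. The metric is complete because it dominates the hyperbolic metric $ds^2+e^{2s}|dy|^2$.

It remains to estimate \eqref{curv}. From now on, implied constants and $c>0$ may depend continuously on $y$, but not on $s$ or $\ell$. The $H_i$ are comparable to $|dy|^2$, and their first two derivatives are $O(1)$. Put
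\begin{gather*}
\nu:=e^{2\lambda s}+e^{2\mu\lambda s},\qquad M:=e^{2s}+\nu,\qquad q:=\nu/M,\\
\Theta:=(1+\lambda|s|)/\ell,\qquad\mathcal E:=q\Theta^2/M.
\end{gather*}
Then $P$ is comparable to $M|dy|^2$.

\emph{The main terms.} Set $\alpha_1:=1+c\lambda q$ and $\alpha_2:=1+c\lambda^2q$. Write $P=\sum_iP^{(i)}$ for the three summands above, with exponents $\lambda_i=1,\lambda,\mu\lambda$. Then $A=\sum_i\lambda_iP^{(i)}\geq\alpha_1P$. By Cauchy--Schwarz,
$$|A(Y_2,\cdot)|_P^2\leq\sum_i\lambda_i^2P^{(i)}(Y_2,Y_2)=\tfrac14\partial_s^2P(Y_2,Y_2).$$
Hence $K_3\leq-\sum_i\lambda_i^2P^{(i)}(Y_2,Y_2)\leq-\alpha_2$.

\emph{The error terms.} For $j=1,2$ we have $|\partial_y^j\lambda|\lesssim\lambda\ell^{-j}$. In coordinates, therefore,
$$|\partial_y^jP|\lesssim\nu\Theta^j,\qquad|A-P|\lesssim\lambda\nu,\qquad|\partial_y(A-P)|\lesssim\lambda\nu\Theta.$$
The Christoffel symbols of $P$ are thus $O(q\Theta)$, and $|K^P|\lesssim\mathcal E$. Also
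$$|\nabla^PA|_P^2=|\nabla^P(A-P)|_P^2\lesssim M^{-3}\lambda^2\nu^2\Theta^2=\lambda^2q\,\mathcal E.$$
So $K_1\leq-\alpha_1+O(\mathcal E)$ and $K_2^2\lesssim\alpha_2\mathcal E$.

We claim that $\mathcal E\lesssim\ell\alpha_1$. There are three cases.
\begin{itemize}
\item If $s\geq0$, then $M\geq(1+\lambda s)^2$, so $\mathcal E\leq q\ell^{-2}=\ell^3\lambda q$.
\item If $-1/\ell\leq\lambda s\leq0$, then $M\geq e^{-2}$ and $\Theta\leq2\ell^{-2}$, so $\mathcal E\lesssim q\ell^{-4}=\ell\lambda q$.
\item If $w:=-\lambda s\geq1/\ell$, then $q/M\leq2e^{-2w+4|s|}\leq2e^{-w}$ and $\Theta\leq w(1+w)$, so $\mathcal E\lesssim1/w\leq\ell$.
\end{itemize}
Choosing $\ell$ small enough as a function of $y$, we obtain $K_1\leq-\frac34\alpha_1$ and $|K_2|\leq\frac14(\alpha_1\alpha_2)^{1/2}$. Then \eqref{curv} is at most $-\frac12\alpha_1\cos^2\beta-\frac34\alpha_2\sin^2\beta\leq-\frac12$.
\end{proof}

We now prove Theorem \ref{blow2}. Apply Lemma \ref{stream} with $d=2$, any admissible $b$, and the integrable function
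$$a(y):=|y|^{-2}\log^{-2}(100/|y|)\,1_{|y|\leq10}.$$
Let $\Omega:=\{-1<t<0,\ |x|<3|t|\}$ and $\Lambda:=\log(100/|t|)$. On $\Omega$ we have $|x-tv|\leq4|t|$ for $|v|<1$, and $a$ is radially decreasing. Also $\int_{|y|\leq4|t|}a\lesssim1/\Lambda$. It follows that
\begin{equation}\label{G-bounds}
\frac{dt^2+|dx|^2}{t^2\Lambda^2}\lesssim G\lesssim\frac{dt^2+|dx|^2}{t^2\Lambda}\quad\text{on }\Omega.
\end{equation}
The lower bound places the origin at infinite $G$-distance, while the upper bound will make the energy small.

For a small constant $c>0$, define
$$\Psi(t,x):=c\Big(\log\Lambda,\ \frac x{|t|\Lambda}\Big).$$
This is a diffeomorphism from $\Omega$ onto an open subset of $\R^3$, and \eqref{G-bounds} gives $G\geq2\Psi^*|dy|^2$. Since $\log\Lambda\to\infty$ as $t\to0$, the image of $\Omega':=\{-\frac12\leq t<0,\ |x|\leq2|t|\}$ is closed in $\R^3$.

Push forward $G$ and the trace-free form $B:=2\,dt^2+|dx|^2$ by $\Psi$. Using a cutoff equal to $1$ near $\Psi(\Omega')$, patch both with $2|dy|^2$ to obtain metrics on all of $\R^3$. Now apply Proposition \ref{realise}. By Lemma \ref{hyper}, $\phi=(0,\Psi)$ is a wave map on $\Omega'$, and it leaves every compact set as $t\to0$.

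Lemma \ref{data} thus supplies data with no global smooth solution. By \eqref{G-bounds}, their energy is $O(1/\log(100/T))$, which tends to $0$ with $T$. Multiplying the target metric by $\frac12$ makes the curvature at most $-1$ and does not affect \eqref{wm}. This proves Theorem \ref{blow2}.

\section{Blowup in higher dimensions}\label{blow3-sec}

Here the relevant part of the hypersurface is compact, so we can use slowly varying warped metrics, as in the work of Farrell and Jones \cite{fj}. Implied constants in this section are absolute.

\begin{proposition}[Pinched realisation]\label{pinch}
Let $\eta>0$ be small. Let $G$ be a Riemannian metric on $S^4$, and let $V$ be a symmetric tensor with $0\leq V\leq\eta G$. Then there is a closed five-manifold with sectional curvatures $-1+O(\eta)$ that contains a collar $((-1,1)\times S^4,\ ds^2+P_s)$, in which $P_0$ and $A|_{s=0}$ are positive constant multiples of $G$ and $G+V$ respectively.
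\end{proposition}

\begin{proof}
Let $\chi$ be a bump function on $(-1,1)$ that equals $1$ on $[-\frac12,\frac12]$, and let $g_{S^4}$ be the unit round metric. For parameters $W\geq2$ and $R\geq W+1$, set
\begin{align*}
H_s&:=\chi(s/W)\,G+(1-\chi(s/W))\,g_{S^4}+2s\chi(s)\coth(R)\,V,\\
P_s&:=\sinh^2(s+R)\,H_s\qquad(s>-R).
\end{align*}
Then $P_0=\sinh^2(R)\,G$ and $A|_{s=0}=\sinh(R)\cosh(R)\,(G+V)$.

Fix $W$ so large, depending on $G$ and $\eta$, that $\partial_sH$ and $\partial_s^2H$ have size $O(\eta)$ relative to $H$. Now let $R\to\infty$. Uniformly on $|s|\leq W$, both $K^P$ and $|\nabla^PA|_P$ tend to zero. Relative to $P$, the forms $A-P$ and $\frac12\partial_s^2P-2P$ have size $O(\eta)+o(1)$. By \eqref{curv}, the curvatures there are $-1+O(\eta)$ once $R$ is large.

For $|s|\geq W$ the metric is that of $\H^5$ in polar coordinates of radius $s+R$. We have therefore modified $\H^5$ only inside a ball. Closed hyperbolic five-manifolds exist by \cite{borel}. Their fundamental groups are residually finite by Malcev's theorem, so they have finite covers containing embedded balls of any given radius. Carry out the modification in such a ball.
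\end{proof}

We now prove Theorem \ref{blow3}, beginning with $d=3$. Let $\kappa>0$ be small. Apply Lemma \ref{stream} with $a(y):=|y|^{-2}$, and with $b=O(1/\kappa)$ a smooth radial probability density supported in the shell $1-2\kappa\leq|v|\leq1-\kappa$. The tensor $G$ is then invariant under dilations. Let $\Omega:=\{t<0,\ |x|<3|t|\}$.

On $\Omega\cap\{t=-1\}$ we have $a(x+v)\geq\frac1{16}$ and $\int bG_v\,dv=dt^2+\frac13|dx|^2+O(\kappa)$. Hence $G\gtrsim dt^2+|dx|^2$ there. The shell has volume $O(\kappa)$, so rearrangement gives
$$0\leq\tr G=\int|x+v|^{-2}\,b(v)(1-|v|^2)\,dv\lesssim\kappa^{1/3}.$$
The dilation-invariant tensor $V:=(\tr G)\,dt^2$ therefore obeys
$$0\leq V\lesssim\kappa^{1/3}G\qquad\text{and}\qquad\tr(G+V)=0\quad\text{on }\Omega.$$

The quotient of $\Omega$ by $(t,x)\mapsto(2t,2x)$ is the product of a circle and an open three-ball, which we embed as an open subset of $S^4$. Let $\Psi:\Omega\to S^4$ be the resulting local diffeomorphism. Both $G$ and $V$ descend to its image. Choose a cutoff $0\leq\chi'\leq1$, compactly supported in the image and equal to $1$ near $\Psi(\{|x|\leq2|t|\})$. Apply Proposition \ref{pinch} to $\chi'G+(1-\chi')g_{S^4}$ and $\chi'V$.

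By Lemma \ref{hyper}, $\phi=(0,\Psi)$ is a wave map on $\{t<0,\ |x|\leq2|t|\}$, with values in a closed manifold of curvature $-1+O(\kappa^{1/3})$. It obeys $\phi(t/2,x/2)=\phi(t,x)$ and is non-constant on $\{|x|\leq|t|\}$, so it has no limit at the origin. For $d>3$, regard $\phi$ as independent of the additional variables. In every case Lemma \ref{data} supplies the required data. Taking $\kappa$ small and rescaling the target metric completes the proof of Theorem \ref{blow3}.

\appendix

\section{A counting lemma}

\begin{lemma}[Few scales imply few points]\label{cover}
Let $\mathcal P\subset\R^3$ be finite, and let $n\geq1$ be an integer. Suppose that no $p\in\mathcal P$ has $n+1$ distances to other points of $\mathcal P$ that differ pairwise by factors of at least $4$. Then $|\mathcal P|<2C^n$ for an absolute constant $C$.
\end{lemma}

\begin{proof}
Any set of diameter $D$ in $\R^3$ is covered by $C$ sets of diameter at most $D/8$. Suppose that $|\mathcal P|\geq2C^n$. By repeated pigeonholing we find $\mathcal P=\mathcal P_0\supset\dots\supset\mathcal P_n$ with $|\mathcal P_n|\geq2$, whose diameters obey $D_{i+1}\leq D_i/8$. Fix $p\in\mathcal P_n$. Each $\mathcal P_i$ contains a point whose distance from $p$ lies in $[D_i/2,D_i]$. These $n+1$ distances contradict the hypothesis.
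\end{proof}

\begin{thebibliography}{99}

\bibitem{borel} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem{bourgain} J. Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. \textbf{12} (1999), 145--171.

\bibitem{cst} T. Cazenave, J. Shatah, A. S. Tahvildar-Zadeh, \emph{Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang--Mills fields}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{68} (1998), 315--349.

\bibitem{ckl} E. Chiodaroli, J. Krieger, J. L\"uhrmann, \emph{Concentration compactness for critical radial wave maps}, arXiv:1611.08557.

\bibitem{dg} R. Donninger, I. Glogi\'c, \emph{On the existence and stability of blowup for wave maps into a negatively curved target}, Anal. PDE \textbf{12} (2019), 389--416.

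\bibitem{fj} F. T. Farrell, L. E. Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. \textbf{2} (1989), 899--908.

\bibitem{grillakis} M. Grillakis, \emph{On the wave map problem}, in Nonlinear wave equations (Providence, RI, 1998), Contemp. Math. \textbf{263}, Amer. Math. Soc., 2000.

\bibitem{helein} F. H\'elein, \emph{R\'egularit\'e des applications faiblement harmoniques entre une surface et une vari\'et\'e riemannienne}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{312} (1991), 591--596.

\bibitem{ks} J. Krieger, W. Schlag, \emph{Concentration compactness for critical wave maps}, EMS Monographs in Mathematics, 2012.

\bibitem{lo} A. Lawrie, S.-J. Oh, \emph{A refined threshold theorem for $(1+2)$-dimensional wave maps into surfaces}, arXiv:1502.03435.

\bibitem{st1} J. Sterbenz, D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. \textbf{298} (2010), 139--230. Numbering as in arXiv:0906.3384.

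\bibitem{st2} J. Sterbenz, D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. \textbf{298} (2010), 231--264. Numbering as in arXiv:0907.3148.

\bibitem{tao2} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. \textbf{224} (2001), 443--544.

\bibitem{tao-series} T. Tao, \emph{Global regularity of wave maps III--VI}, preprints, 2008--2009. Part III is arXiv:0805.4666 and Part VI is arXiv:0906.2833.

\bibitem{tao7} T. Tao, \emph{Global regularity of wave maps VII. Control of delocalised or dispersed solutions}, arXiv:0908.0776.

\bibitem{tao-super} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE \textbf{9} (2016), 1999--2030.

\bibitem{tataru} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. \textbf{127} (2005), 293--377.

\bibitem{wei} X. Wei, \emph{Finite-time blowup for six-dimensional wave maps into a negatively curved target}, arXiv:2611.35933.

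\end{thebibliography}

\end{document}
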